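\documentclass[reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\back}{\backslash}
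\newcommand{\ov}{\overline}

\title{Thom forms and Shintani zeta functions of arbitrary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every rational representation of a semisimple group, we prove that a Dirichlet series counting integral orbits by the height of their invariants continues meromorphically to the whole plane, with poles in an explicit set of rational numbers. No prehomogeneity is assumed. We deduce an asymptotic formula with power saving for the number of nondegenerate integral orbits of bounded height in every representation that has stable points. The proof expresses orbit counts as integrals of Thom forms over a locally symmetric space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a semisimple group over $\Q$ act on a vector space $V$. By a theorem of Borel and Harish-Chandra \cite{BHC}, an arithmetic group has only finitely many orbits of nondegenerate lattice points with bounded invariants. A basic problem of arithmetic statistics is to find out how this number grows with the bound.

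When $V$ is prehomogeneous, so that there is a single invariant, one has the zeta functions of Sato and Shintani \cite{SS, Shintani}. Their meromorphic continuation gives the main term as well as all lower order terms of the smoothed count.

When there are several invariants, the available results come from the geometry of numbers and depend on an analysis of the cusps in each case. Bhargava and Shankar counted the generic orbits of binary quartic and ternary cubic forms \cite{BS2, BS3}, and there is an axiomatic version of their method for coregular representations \cite{BSW}. Shankar, Siad, Swaminathan and Varma \cite[\S1]{SSSV} pose the asymptotic count of \emph{all} nondegenerate orbits as a fundamental question for coregular representations. They answer it for split orthogonal groups acting on quadratic forms, and they survey the other known cases, such as Oller's work on Vinberg representations.

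Much less is known about zeta functions in this setting. Yukie \cite{Yukie} introduced a zeta integral for binary forms of any degree. He found some of its poles, and he remarked that he could not deduce counting theorems from them. For quartic forms his integral is continued to a half plane containing two poles. Shankar and Taniguchi \cite{ST} recently obtained two terms with the corresponding exponents in the count of quartic forms. They used a slicing argument, since Shintani's method was not available.

In this paper we obtain the meromorphic continuation to all of $\C$, and the asymptotic count of nondegenerate orbits, for arbitrary representations.

\subsection{Class numbers}
Let $\bG\ne 1$ be a connected semisimple group over $\Q$ and let $V$ be a rational representation of dimension $n$. Number fields are included by restriction of scalars. Put $G=\bG(\R)$ and $V_\R=V(\R)$. Let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup. Let $L\subset V(\Q)$ be a nonempty $\Gamma$-stable finite union of cosets of a lattice; this allows for congruence conditions.

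Choose homogeneous generators $p_1,\dots,p_m$ of $\Q[V]^{\bG}$ of positive degree. A \emph{height} is a function $\hgt=f(p_1,\dots,p_m)$ on $V_\R$, where $f\colon\R^m\to\R_{\ge0}$ is continuous, is positive away from $0$, and satisfies $f(t^{\deg p_1}y_1,\dots,t^{\deg p_m}y_m)=tf(y)$ for $t>0$. We call it \emph{smooth} or \emph{Lipschitz} if $f$ is smooth or locally Lipschitz away from $0$. The usual height $\max_i|p_i|^{1/\deg p_i}$ is Lipschitz.

A vector is \emph{stable} if its $\bG$-orbit is closed and its stabilizer is finite. A stable orbit $\Gamma x$ is customarily counted with weight $1/|\Gamma_x|$. We extend this weight to all orbits.

\begin{defn}
Let $x\in V(\Q)$. If the orbit $Gx$ is not closed, put $e(x)=0$. If it is closed, put
\[
e(x)=(-1)^{d(x)}\chi(\Gamma_x).
\]
Here $d(x)$ is the dimension of the symmetric space of the reductive group $G_x$, and $\chi(\Gamma_x)\in\Q$ is the Euler characteristic of the stabilizer \cite{Serre}.
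\end{defn}

For stable $x$ we have $e(x)=1/|\Gamma_x|$. For binary quadratic forms, the sum of $e(x)$ over the classes of a negative discriminant is the Hurwitz class number, and $e(0)=-1/12$.

\subsection{Main result}
Fix a minimal rational parabolic subgroup of $\bG$ and a maximal $\Q$-split torus in it. Let $\fa$ be the real Lie algebra of the torus, $\fa^+$ the closed positive chamber, and $\Pi$ the set of simple roots. Let $2\rho$ be the sum of the positive roots, with multiplicities. Choose a $\Q$-basis of $V$ consisting of weight vectors, with weights $w_1,\dots,w_n$. Define
\begin{equation}\label{eq:E}
E(\lambda)=\sum_{i=1}^n\max\big(0,1+w_i(\lambda)\big)-2\rho(\lambda),\qquad \lambda\in\fa^+.
\end{equation}
A \emph{vertex} is a point $\lambda\in\fa^+$ that is the unique solution of some of the equations $\alpha(\lambda)=0$ $(\alpha\in\Pi)$ and $w_i(\lambda)=-1$. Put
\[
\cE=\Big\{E(\lambda)-\sum_{\alpha\in\Pi}m_\alpha\,\alpha(\lambda)\ \Big|\ \lambda\text{ a vertex},\ m_\alpha\in\Z_{\ge0}\Big\}.
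\]
This set is bounded above and consists of rational numbers with bounded denominators.

\begin{thm}[see \S\ref{ss:proofs}]\label{thm:zeta}
Let $\hgt$ be a smooth height. Let $\omega$ be a smooth $G$-invariant function on $\{\hgt\neq0\}$ that is invariant under positive scalars, for example $\omega=1$. The series
\[
\xi(s)=\sum_{x\in\Gamma\back L,\ \hgt(x)\ne0}e(x)\,\omega(x)\,\hgt(x)^{-s}
\]
converges absolutely for $\operatorname{Re}s$ large and continues meromorphically to $\C$. Its poles lie in $\cE$ and have order at most $1+\rk_\Q\bG$. Away from the poles, it has polynomial growth in vertical strips.
\end{thm}

There is a counterpart for smoothed counts. Fix any height. For $B>0$, let $\cD_B$ be the space of smooth $G$-invariant functions on $V_\R$ that are supported in $\{\hgt\le B\}$. For $\phi\in\cD_B$ put
\[
N(\phi,T)=\sum_{x\in\Gamma\back L}e(x)\,\phi(x/T).
\]
This is a finite sum. We write $\|\phi\|_k$ for the $C^k$-norm of $\phi$ on a ball in $V_\R$ whose radius is sufficiently large in terms of $B$.

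\begin{thm}[see \S\ref{ss:proofs}]\label{thm:expansion}
For $\phi\in\cD_B$ there are polynomials $Q_{c,\phi}$, $c\in\cE$, of degree at most $\rk_\Q\bG$, with the following property. For every $s_0\in\R\setminus\cE$ there is $k$ such that
\[
N(\phi,T)=\sum_{c\in\cE,\ c>s_0}T^c\,Q_{c,\phi}(\log T)+O\big(\|\phi\|_k\,T^{s_0}\big),\qquad T\ge2.
\]
The number $k$ and the implied constant are independent of $\phi\in\cD_B$.
\end{thm}

If $\omega$ or $\phi$ vanishes at the points that are not stable, these theorems count stable orbits with their usual weights. For binary quartic forms we have $\cE=\{5,\frac92,4,\dots\}$. The first two elements are the exponents of \cite{Yukie, ST}, and the continuation in \cite{Yukie} covers $\operatorname{Re}s>4$ in our normalization. In Example \ref{ex:quartic} we also continue the series over all quartic forms of nonzero discriminant to $\C$.

\subsection{Counting nondegenerate orbits}
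Let $\Delta\in\Q[V]^{\bG}$ be homogeneous of degree $d>0$, and assume that all real points with $\Delta\ne0$ are stable. Let $\Omega$ be a nonempty $G$-stable union of connected components of $\{x\in V_\R\mid\Delta(x)\neq0\}$. Put
\[
N_\Omega(T)=\sum_{x\in\Gamma\back(L\cap\Omega),\ \hgt(x)\le T}\frac1{|\Gamma_x|}.
\]
For $\lambda\in\fa^+$, let $V_\lambda\subset V$ be spanned by the basis vectors with $w_i(\lambda)\ge-1$. Let $\Lambda$ be the set of $\lambda\in\fa^+$ for which $V_\lambda$ contains a point of $\Omega\cap\bG(\Q)L$. If $L$ is a lattice, this just means that $V_\lambda(\R)$ meets $\Omega$. The set $\Lambda$ is a finite union of compact polytopes. Let $a$ be the maximum of $E$ on $\Lambda$, and let $b$ be the dimension of the subset of $\Lambda$ on which it is attained.

\begin{thm}[see \S\ref{s:sharp}]\label{thm:sharp}
Let $\hgt$ be a Lipschitz height. There are $\delta>0$ and a polynomial $Q$ of degree exactly $b$, with positive leading coefficient, such that
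\[
N_\Omega(T)=T^a\,Q(\log T)+O(T^{a-\delta}).
\]
We always have $a\ge\dim V$. There is a nonzero invariant $\Delta_0$ such that $a=\dim V$ whenever $\Delta_0$ divides $\Delta$.
\end{thm}

This answers the question of \cite{SSSV} in every representation with stable points, coregular or not, up to a closed formula for the coefficients of $Q$. We do not obtain such a formula. Nor do we prove a functional equation, decide which points of $\cE$ are actually poles, or separate irreducible from reducible orbits. For quartic forms, the sharp count in \cite{ST} is more precise than Theorem \ref{thm:sharp}.

\subsection{Strategy of proof}
The main idea comes from the construction of Gaussian test functions by Mihatsch, Sankaran and Yang \cite{MSY}. They pull the Kudla--Millson form, viewed as a Thom form, back to the symmetric space of $\mathrm{GL}_n(\R)$. The Jacquet--Rallis orbital integrals of the resulting Schwartz function are then intersection numbers, so they are known exactly, however close the orbit is to the singular locus. Test functions of this kind are what one needs to turn a zeta integral with several invariants into a Dirichlet series.

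The construction in \cite{MSY} uses a bundle whose rank happens to equal the dimension of the symmetric space. For general $V$ we use the tangent bundle of $X=G/K$, with a Thom form $U$. The section attached to $x\in V_\R$ is the gradient of the Kempf--Ness function $F_x(gK)=\|g^{-1}x\|^2$. For stable $x$ it has a single zero, of index $1$.

The remaining difficulty is caused by the lattice points that are not stable. We deal with all of them at once by subtracting from $F_x$ a fixed function $\beta$ on $\Gamma\back X$ that grows linearly in the cusps. For torsion-free $\Gamma$, this leads to the identity
\begin{equation}\label{eq:key}
N(\phi,T)=\int_{\Gamma\back X}\ \sum_{x\in L}\phi(x/T)\,\big(\nabla F_{x/T}-\nabla\beta\big)^*U .
\end{equation}
The integrand has compact support, so no truncation is needed. The sum is over all of $L$, so Poisson summation applies with no singular terms to remove. After a polyhedral subdivision of the cusps, the Mellin transform of \eqref{eq:key} becomes a finite sum of Mellin transforms of smooth functions on cubes.

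Several ingredients have precedents. Exhaustion functions like $\beta$ occur in Harder's Gauss--Bonnet formula \cite{Harder}. Euler characteristics such as $e(x)$ occur as local terms in the topological trace formula \cite{GM}. Sakellaridis \cite{Sak} studied the asymptotics of theta series on toric compactifications, and our last step is an elementary case of Melrose's push-forward theorem \cite{Melrose}. The bounds in \S\ref{ss:bounds} use Bhargava's method of averaging over fundamental domains, as in \cite{BS2}.

\section{Setting}

Replacing $\Gamma$ by a subgroup of finite index multiplies all our sums by the index, because Euler characteristics are multiplicative in finite covers. In the proofs we therefore assume that $\Gamma$ is torsion-free and lies in the identity component of $G$.

\subsection{Norm functions}
Choose a maximal compact subgroup $K\subset G$ whose Cartan decomposition $\fg=\mathfrak k\oplus\fp$ satisfies $\fa\subset\fp$. Give $X=G/K$ the Killing metric and an orientation, and put $Y=\Gamma\back X$. An element $g\in G$ identifies the tangent space at $gK$ with $\fp$. We call this identification \emph{the frame $g$}.

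Choose a $K$-invariant inner product on $V_\R$ for which $\fp$ acts by symmetric operators. Put $F_x(gK)=\|g^{-1}x\|^2$. If $u=g^{-1}x$ and $\xi\in\fp$, then
\begin{equation}\label{eq:geodesic}
F_x(ge^{t\xi}K)=\|e^{-t\xi}u\|^2 .
\end{equation}
This function of $t$ is constant if $\xi u=0$ and strictly convex otherwise. In the frame $g$, the gradient and the Hessian of $F_x$ are the quadratic functions $\mu(u)\in\fp$ and $\nu(u)\in\operatorname{End}(\fp)$ given by
\[
\langle\mu(u),\xi\rangle=-2(\xi u,u),\qquad \langle\nu(u)\xi,\xi'\rangle=4(\xi u,\xi' u).
\]
We use the real Kempf--Ness theorem \cite{RS}: $F_x$ has a critical point if and only if $Gx$ is closed. This holds if and only if the $\bG$-orbit of $x$ is Zariski closed \cite{Birkes}.

\begin{lem}\label{lem:KN}
(1) Suppose that $Gx$ is closed. The critical set $X_x$ of $F_x$ is its set of minima. It is a complete totally geodesic submanifold, equal to the symmetric space of $G_x$. The Hessian of $F_x$ is positive definite on its normal bundle.

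\smallskip\noindent
(2) We have $\|u\|^2\ll|\mu(u)|+\hgt(u)^2$ for all $u\in V_\R$. Equivalently, $F_x\ll|\nabla F_x|+\hgt(x)^2$.
\end{lem}
\begin{proof}
(1) Let $gK$ be critical, let $u=g^{-1}x$, and put $\fp_u=\{\xi\in\fp\mid\xi u=0\}$. By \eqref{eq:geodesic}, the critical set and the set of minima both equal $g\exp(\fp_u)K$. This is a convex submanifold. The group $G_x\supset g\exp(\fp_u)g^{-1}$ acts on it transitively with compact stabilizers. The kernel of $\nu(u)$ is $\fp_u$.

(2) Both sides are continuous and homogeneous of degree $2$. If the right side vanishes, then the orbit of $u$ is closed and all $p_i(u)$ are zero. Hence $u=0$.
\end{proof}

\subsection{Cusps}
We recall the Borel--Serre construction \cite[\S\S5, 7, 9]{BoSe}. There is a manifold with corners $\ov X$ with interior $X$ on which $\bG(\Q)$ acts. The group $\Gamma$ acts properly and freely, and $\ov Y=\Gamma\back\ov X$ is compact. The strata $X^P$ of $\ov X$ are indexed by the rational parabolic subgroups, with $X^G=X$. The corner $X(P)=\bigcup_{P'\supset P}X^{P'}$ is open.

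Let $P$ be standard, with rational Langlands decomposition $P=N_PM_PA_P$ and $\fa_P=\operatorname{Lie}A_P\subset\fa$. Put $\fa_P^+=\fa_P\cap\fa^+$ and $X_P=M_P/(M_P\cap K)$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots that are nonzero on $\fa_P$. For $H\in\fa_P$ write $q_j=e^{-\alpha_j(H)}$. Then $nme^HK\mapsto(n,m,q)$ extends to a diffeomorphism
\[
X(P)\simeq N_P\times X_P\times[0,\infty)^r,
\]
under which $X^P$ is the locus $q=0$.

Consider a point of $\ov X$ in $\gamma X^P$, with $\gamma\in\bG(\Q)$ and $P$ standard. Take a small closed coordinate ball $D\subset N_P\times X_P$ around the corresponding point. Lift it to $N_PM_P$, and multiply on the right by an element of $A_P$ that lies deep in the chamber. This gives a smooth map $\sigma\colon D\to P$. Put
\[
g(y,H)=\gamma\,\sigma(y)\,e^H,\qquad y\in D,\ H\in\fa_P^+.
\]
The map $(y,q)\mapsto g(y,H)K$ extends to an embedding of $D\times[0,1]^r$ into $\ov Y$, whose image is a neighbourhood of the given point. We call it a \emph{chart}. In a chart,
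\begin{equation}\label{eq:chart}
\vol=j(y)\,e^{-2\rho(H)}\,dy\,dH,\qquad g(y,H)^{-1}x=h(y,q)\,e^{-H}\gamma^{-1}x ,
\end{equation}
where $j$ is smooth and positive and $h(y,q)=e^{-H}\sigma(y)^{-1}e^H$. The roots of $\fa_P$ in $N_P$ are sums of the $\alpha_j$. Hence $h$ extends to a smooth map $D\times[0,1]^r\to G$.

\begin{prop}\label{prop:beta}
There is a smooth proper function $\beta\colon Y\to\R$, bounded below, such that the following holds in every sufficiently small chart.

\smallskip\noindent
(1) The gradient and the Hessian of $\beta$ in the frame $g(y,H)$ extend to smooth functions $\beta_1$ and $\beta_2$ on $D\times[0,1]^r$.

\smallskip\noindent
(2) For every unit vector $H'\in\fa_P^+$, the derivative of $\beta$ along the unit speed geodesic ray $t\mapsto g(y,H+tH')K$, $t\ge0$, is at least $2$.
\end{prop}
\begin{proof}
Let $P$ be standard. On $X(P)$ consider $\ell=-\sum_j\log q_j$, and a function $\kappa\ge0$ pulled back from a smooth compactly supported function on $X_P\times[0,\infty)^r$. Both are $N_P$-invariant. Transport them by an element of $\bG(\Q)$ to the corner of a conjugate $P'$. The support of $\kappa$ is then compact modulo $\Gamma\cap N_{P'}$. So it is closed in $\ov X$, and its translates by $\Gamma/(\Gamma\cap N_{P'})$ are locally finite. Since $\ov Y$ is compact, finitely many such choices give a $\Gamma$-stable locally finite family $(P_\iota,\kappa_\iota,\ell_\iota)$ with $\sum\kappa_\iota>0$ on $\ov X$. Put
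\[
\beta=\sum_\iota\kappa_\iota\ell_\iota\Big/\sum_\iota\kappa_\iota .
\]

Let $p\in X^P$. After translating by $\bG(\Q)$, we may assume that $P$ is standard. If $p$ lies in the support of $\kappa_\iota$, then $P_\iota\subset P$ and $N_P\subset N_{P_\iota}$. So $\kappa_\iota$ and $\ell_\iota$ are $N_P$-invariant. Moreover, $e^{-\ell_\iota}$ is a product of defining functions of the boundary hypersurfaces of $X(P_\iota)$. Near $p$ it is therefore a positive smooth multiple of $q_1\cdots q_r$. It follows that, near $p$,
\begin{equation}\label{eq:beta}
\beta(nme^HK)=\sum_j\alpha_j(H)+\beta_0(m,q),
\end{equation}
where $\beta_0$ is smooth up to the boundary and independent of $n$. In particular $\beta$ tends to $+\infty$ at the boundary of $\ov Y$.

Let $g=nme^H$, and let $p'=n'm'e^{H'}\in P$ be close to $1$. By \eqref{eq:beta},
\[
\beta(gp'K)=\sum_j\alpha_j(H+H')+\beta_0\big(mm',(q_je^{-\alpha_j(H')})_j\big).
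\]
All derivatives of positive order in $p'$ at $p'=1$ are smooth in $(m,q)$ up to the boundary. Since $P\to X$ is a submersion, the gradient and the Hessian in the frame $g$ are fixed linear combinations of these derivatives. This proves (1).

The derivative in (2) equals $\sum_j\alpha_j(H')(1-q_j\,\partial\beta_0/\partial q_j)$. Close to $p$ it is at least $\frac12\sum_j\alpha_j(H')$. This is bounded below by a positive constant that depends only on the root system. Multiplying $\beta$ by a constant gives (2).
\end{proof}

We fix $\beta$, and finitely many such charts whose interiors cover $\ov Y$. By (1), the number $C_\beta=\sup|\nabla\beta|$ is finite.

\section{Intersection numbers}

\subsection{Thom forms}
Mathai and Quillen \cite{MQ} attach a Gaussian Thom form to every oriented Euclidean vector bundle with a metric connection, naturally in these data; see also \cite[\S1.6]{BGV}. Apply this to $TX$. Pull the form back by $v\mapsto v/\sqrt{1-|v|^2}$ to the open unit disc bundle, and extend it by zero. The result is a smooth closed form $U$ on $TX$ of degree $\dim X$. It is supported in the unit disc bundle and has integral $1$ on each fibre.

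By naturality there is a smooth function $J$ on $\fp\times\operatorname{End}(\fp)$, with $J(v,\cdot)=0$ for $|v|\ge1$, such that
\begin{equation}\label{eq:J}
s^*U=J(s,\nabla s)\vol
\end{equation}
for every vector field $s$ on $X$. Here $s$ and $\nabla s$ may be read in any frame $g\in G$.

Let $\Gamma'\subset\Gamma$ be a subgroup, and let $s$ be a vector field on $\Gamma'\back X$ with compact zero set. Its \emph{index} is its intersection number with the zero section. The index is constant in homotopies whose zeros stay in a compact set. If $|s|\ge1$ outside a compact set, then
\begin{equation}\label{eq:PH}
\int_{\Gamma'\back X}s^*U=\operatorname{index}(s).
\end{equation}
Indeed, by Stokes' theorem we may perturb $s$ on a compact set so that its zeros are nondegenerate. We may then multiply it by a constant that tends to infinity.

\subsection{Escape to the cusps}
The next lemma says that, far out in a cusp, $\nabla F_x$ cannot cancel $\nabla\beta$.

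\begin{lem}\label{lem:escape}
There is a constant $C$ with the following property. Let $x\in L$ and $R\ge2$. Let $z=g(y,H)K$ be a point in one of our charts with $F_x(z)\le R$ and $|H|>C\log R$. Then there is a unit speed geodesic ray from $z$ along which $F_x$ is non-increasing and $\beta$ has derivative at least $2$.
\end{lem}
\begin{proof}
Let $x_i'$ be the coordinates of $x'=\gamma^{-1}x$, and let $S=\{i\mid x_i'\ne0\}$. By \eqref{eq:chart}, uniformly in the chart,
\begin{equation}\label{eq:box}
F_x\big(g(y,H)K\big)\asymp\sum_{i\in S}e^{-2w_i(H)}|x_i'|^2 .
\end{equation}
The $x_i'$ have bounded denominators. Hence $w_i(H)\ge-C_1\log R$ for $i\in S$, with a constant $C_1$. Consider the cone of all $H'\in\fa_P^+$ with $w_i(H')\ge0$ for $i\in S$. If it is zero, then the polyhedron $\{H'\in\fa_P^+\mid w_i(H')\ge-1\text{ for }i\in S\}$ is bounded, so $|H|\ll\log R$. There are finitely many $S$, so this is excluded when $C$ is large.

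Thus the cone contains a unit vector $H'$. By \eqref{eq:box}, $F_x$ is bounded on the ray $g(y,H+tH')K$. A bounded convex function on a half line is non-increasing. The assertion on $\beta$ is Proposition \ref{prop:beta}(2).
\end{proof}

We will also use the following remark. If $Z\subset X$ is compact and $R>0$, then only finitely many $x\in L$ satisfy $\min_ZF_x\le R$. In particular, for fixed $x\in L$ the map
\begin{equation}\label{eq:proper}
\Gamma_x\back\{z\in X\mid F_x(z)\le R\}\longrightarrow Y
\end{equation}
is proper.

\subsection{The index}

\begin{prop}\label{prop:index}
Let $x\in L$ and $c>0$. The vector field $c\nabla F_x-\nabla\beta$ on $Y_x=\Gamma_x\back X$ has norm greater than $1$ outside a compact set. Its index is $e(x)$.
\end{prop}
\begin{proof}
On the set where $|\nabla F_x|\le(1+C_\beta)/c$, the function $F_x$ is bounded by Lemma \ref{lem:KN}(2). By Lemma \ref{lem:escape} and \eqref{eq:proper}, there is a compact set $C_x\subset Y_x$ such that every point $z\notin C_x$ of this set is the origin of a ray as in Lemma \ref{lem:escape}. Pairing with the initial vector of the ray, we find
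\begin{equation}\label{eq:outside}
|c'\,\nabla F_x(z)-\nabla\beta(z)|>1\qquad\text{for all }z\notin C_x\text{ and }c'\ge c.
\end{equation}
(Where $|\nabla F_x|>(1+C_\beta)/c$, this is obvious.) So the index is defined. It does not change if $c$ is replaced by any smooth function $c'\ge c$ on $Y_x$.

\medskip\noindent
(1) Suppose that $Gx$ is not closed. Then $\nabla F_x$ vanishes nowhere, and we may take $c'=c+(1+C_\beta)/|\nabla F_x|$. The resulting field has no zeros, so the index is $0$.

\medskip\noindent
(2) Suppose that $Gx$ is closed, and put $Z=\Gamma_x\back X_x$. By \eqref{eq:proper}, the restriction $\beta_Z$ of $\beta$ to $Z$ is proper and bounded below. At a point of $Z\setminus C_x$, the ray from Lemma \ref{lem:escape} stays in $Z$, because $F_x$ is already minimal there. Hence the critical set of $\beta_Z$ lies in $C_x$.

Let $\pi\colon Y_x\to Z$ be induced by the nearest point projection $X\to X_x$. Choose a relatively compact open set $O\subset Z$ containing $\pi(C_x)$. Put
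\[
W=\{z\mid\pi(z)\in O,\ \operatorname{dist}(z,Z)<\varepsilon\},\qquad \beta_t=(1-t)\beta+t\,\beta_Z\circ\pi\quad(0\le t\le1).
\]
At each point of $\partial O$ we have $d\beta_Z\neq0$. By Lemma \ref{lem:KN}(1), there is a local Killing field $\xi$ coming from $\operatorname{Lie}G_x$ with $d\beta_Z(\xi)>0$ at that point. In a neighbourhood of the point in $Y_x$, we then have $d\beta_t(\xi)>0$ for all $t$, while $dF_x(\xi)=0$. Since $\partial O$ is compact, we can fix $\varepsilon$ so small that no function $c'F_x-\beta_t$, with $c'$ constant, has a critical point on the part of $\partial W$ above $\partial O$.

The rest of $\partial W$ is contained in a compact set on which $\nabla F_x\ne0$. The same is true of $C_x\setminus W$. So for a large constant $c'$, all critical points of $c'F_x-\beta$ lie in $W$, and no $c'F_x-\beta_t$ has a critical point on $\partial W$. Our index therefore equals that of $\nabla(c'F_x-\beta_Z\circ\pi)$ on $W$.

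Perturb $\beta_Z$ on a compact subset of $O$ so that it becomes a Morse function. Along the geodesics normal to $Z$, the function $F_x$ increases strictly and $\beta_Z\circ\pi$ is constant. Hence the critical points of $c'F_x-\beta_Z\circ\pi$ are those of $\beta_Z$. At such a point the Hessian is the direct sum of a positive definite form and $-\operatorname{Hess}\beta_Z$. By Morse theory the index is $(-1)^{\dim Z}\chi(Z)$. This equals $e(x)$, since $X_x$ is contractible.
\end{proof}

For $u\in V_\R$, write $s_u=\nabla F_u-\nabla\beta$.

\begin{thm}\label{thm:key}
Let $\phi\in\cD_B$ and $T\ge1$. The form
\[
\sum_{x\in L}\phi(x/T)\,s_{x/T}^*U
\]
is $\Gamma$-invariant, and its integral over $Y$ is $N(\phi,T)$. In each chart, all terms vanish unless $|H|\ll_B1+\log T$, and only finitely many terms are nonzero.
\end{thm}
\begin{proof}
Suppose that the term of $x$ is nonzero at $z$. Then $\hgt(x/T)\le B$ and $|\nabla F_{x/T}(z)|\le1+C_\beta$. Lemma \ref{lem:KN}(2) gives $F_x(z)\ll_BT^2$. A ray as in Lemma \ref{lem:escape} would force $|s_{x/T}(z)|\ge2$, so $|H|\ll_B1+\log T$. The finiteness follows from the remark before \eqref{eq:proper}. In particular, only finitely many $\Gamma$-orbits contribute.

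We have $s_{\gamma u}=\gamma_*s_u$ for $\gamma\in\Gamma$. So the form is invariant, and its integral unfolds to
\[
\sum_{x\in\Gamma\back L}\phi(x/T)\int_{Y_x}s_{x/T}^*U.
\]
By \eqref{eq:PH} and Proposition \ref{prop:index} with $c=T^{-2}$, the inner integral is $e(x)$.
\end{proof}

\section{Zeta functions}

\subsection{Reduction to a torus}
Choose a smooth partition of unity on $\ov Y$ subordinate to our charts. Consider one chart, and let $\kappa$ be its member of the partition. For $u\in V_\R$ and $u'=h(y,q)u$, put
\[
\Phi(y,q;u)=\kappa(y,q)\,j(y)\,\phi(u')\,J\big(\mu(u')-\beta_1(y,q),\ \nu(u')-\beta_2(y,q)\big).
\]
This function is smooth on $D\times[0,1]^r\times V_\R$. By Lemma \ref{lem:KN}(2), it vanishes for $u$ outside a ball that depends only on $B$. Its $C^k$-norm is $O(\|\phi\|_k)$.

Write $T=e^\tau$ and $L'=\gamma^{-1}L$. By \eqref{eq:chart}, \eqref{eq:J} and Theorem \ref{thm:key}, $N(\phi,e^\tau)$ is the sum over the charts of
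\begin{equation}\label{eq:torus}
\int_{\fa_P^+}e^{-2\rho(H)}\int_D\ \sum_{x\in L'}\Phi\big(y,q;e^{-\tau}e^{-H}x\big)\,dy\,dH .
\end{equation}
Only $|H|\ll1+\tau$ contributes. So \eqref{eq:torus} is bounded by a power of $T$, even after replacing $\Phi$ by $|\Phi|$. Since $|e(x)|\le\int_{Y_x}|s_{x/T}^*U|$, the sum $\sum|e(x)\phi(x/T)|$ is bounded by a power of $T$ as well.

\begin{lem}\label{lem:poisson}
Let $\Phi\in C_c^\infty([0,1]^r\times\R^n)$ and $S\subset\{1,\dots,n\}$. For $\eta\in(0,1]^n$, put $\epsilon_i=\eta_i$ if $i\in S$ and $\epsilon_i=\eta_i^{-1}$ otherwise. Then
\[
\Theta(q,\eta)=\Big(\prod_{i\in S}\eta_i\Big)\sum_{x\in L'}\Phi(q;\epsilon_1x_1,\dots,\epsilon_nx_n)
\]
extends smoothly to $[0,1]^{r+n}$, and $\partial\Theta/\partial\eta_i$ vanishes to infinite order at $\eta_i=0$. For $\Phi$ supported in a fixed compact set, each $C^k$-norm of $\Theta$ is bounded by a multiple of some $C^{k'}$-norm of $\Phi$.
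\end{lem}
\begin{proof}
We may assume that $L'$ is a coset of $M\Z^n$ for an integer $M\ge1$. Poisson summation in the variables indexed by $S$ gives
\[
\Theta(q,\eta)=\sum_zc_z\,\widehat\Phi(q;z_1/\eta_1,\dots,z_n/\eta_n).
\]
Here $z$ runs over a coset of a lattice in $\Q^n$, and the constants $c_z$ are bounded. The partial Fourier transform $\widehat\Phi$ is a Schwartz function. The nonzero coordinates $z_i$ are bounded away from zero. So for every $A$, each derivative of the term of $z$ is $O\big((1+|z|)^{-A}\prod_{z_i\neq0}\eta_i^A\big)$, with a constant controlled by finitely many derivatives of $\Phi$. If $z_i=0$, the term does not depend on $\eta_i$. All assertions follow.
\end{proof}

\subsection{Meromorphic continuation}\label{ss:proofs}
For $\operatorname{Re}s$ large, put
\[
\cM(\phi,s)=\int_0^\infty N(\phi,e^\tau)\,e^{-s\tau}\,d\tau .
\]

\begin{prop}\label{prop:mellin}
The function $\cM(\phi,s)$ continues meromorphically to $\C$. Its poles lie in $\cE$ and have order at most $1+\rk_\Q\bG$. Given $s_0\in\R$ and $\varepsilon>0$, there is $k$ such that $\cM(\phi,s)\ll\|\phi\|_k$ for all $\phi\in\cD_B$ and all $s$ with $\operatorname{Re}s\ge s_0$ and $\operatorname{dist}(s,\cE)\ge\varepsilon$.
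\end{prop}
\begin{proof}
Insert \eqref{eq:torus} and carry out the integral over $D$. We obtain integrals over $(\tau,H)\in\R_{\ge0}\times\fa_P^+$. Cut this cone along the hyperplanes $l_i=0$, where $l_i(\tau,H)=\tau+w_i(H)$. Triangulate the pieces without adding new rays. It suffices to treat one of the resulting simplicial cones.

Choose generators $v_0,\dots,v_r$ of this cone on which all $\alpha_j$ and all $l_i$ take integer values. Each generator is a positive multiple of $(1,\lambda)$ for a vertex $\lambda$, or has the form $(0,H')$ with $H'\neq0$. Use the coordinates $t\in(0,1]^{r+1}$ defined by $(\tau,H)=-\sum_k(\log t_k)v_k$. Since each $l_i$ has constant sign on the cone, the functions
\[
q_j=\prod_kt_k^{\alpha_j(v_k)},\qquad \eta_i:=e^{-|l_i|}=\prod_kt_k^{|l_i(v_k)|}
\]
are monomials with nonnegative integer exponents. The function $\widetilde E=\sum_i\max(0,l_i)-2\rho$ is linear on the cone, and $\widetilde E(1,\lambda)=E(\lambda)$.

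Apply Lemma \ref{lem:poisson}, with $S$ the set of $i$ such that $l_i\ge0$ on the cone. Up to a constant, our integral becomes
\begin{equation}\label{eq:cube}
\int_{[0,1]^{r+1}}\psi(t)\prod_kt_k^{z_k}\,\frac{dt_k}{t_k},\qquad z_k=s\,\tau(v_k)-\widetilde E(v_k),
\end{equation}
where $\psi(t)=\Theta(q(t),\eta(t))$ is smooth on the closed cube.

Expand $\psi$ to high order by Taylor's formula, with remainder, in each variable. This continues \eqref{eq:cube} to a meromorphic function of $(z_0,\dots,z_r)$. Its only possible poles are simple poles along $z_k=-m$, for those $m\in\Z_{\ge0}$ for which $\partial_{t_k}^m\psi|_{t_k=0}$ is not identically zero. If the $\operatorname{Re}z_k$ are bounded below and the $z_k$ stay away from these poles, the same expansion bounds \eqref{eq:cube} by finitely many derivatives of $\psi$. It remains to see which $m$ can occur.

Suppose that $v_k=(0,H')$. Let $t_k\to0$ with the other coordinates fixed and positive. Then $\tau$ is fixed and $|H|\to\infty$, so $\psi$ eventually vanishes by Theorem \ref{thm:key}. By continuity, all Taylor coefficients at $t_k=0$ vanish. There is no pole in $z_k$, so we may substitute the constant value $z_k=-\widetilde E(v_k)$.

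Suppose that $v_k=\tau(v_k)(1,\lambda)$. If $l_i(v_k)=0$, then $\eta_i$ is independent of $t_k$. If $l_i(v_k)\neq0$, then replacing $\eta_i$ by $0$ does not change the Taylor series of $\psi$ in $t_k$, by Lemma \ref{lem:poisson}. So only the $q_j$ contribute to this series, and $m$ has the form $\sum_jm_j\alpha_j(v_k)$ with $m_j\in\Z_{\ge0}$. The equation $z_k=-m$ then reads $s=E(\lambda)-\sum_jm_j\alpha_j(\lambda)\in\cE$.

Finally, the number of variables is $r+1\le1+\rk_\Q\bG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
Choose $\varphi\in C_c^\infty(\R_{>0})$ with $\varphi\ge0$ and $\int\varphi(t)\,dt/t=1$. Put $\phi_s=\omega\cdot\varphi(\hgt)\cdot\hgt^{-s}$. This is an entire family in a fixed space $\cD_B$, and each $\|\phi_s\|_k$ grows polynomially in vertical strips. By the bounds following \eqref{eq:torus}, for $\operatorname{Re}s$ large we have the absolutely convergent identity
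\[
\xi(s)=\int_0^\infty N(\phi_s,T)\,T^{-s}\,\frac{dT}T=\int_0^1N(\phi_s,T)\,T^{-s}\,\frac{dT}T+\cM(\phi_s,s).
\]
The integral over $(0,1)$ involves finitely many orbits, and its integrand vanishes for small $T$. So it is entire, of polynomial growth in vertical strips. Now apply Proposition \ref{prop:mellin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Let $\varrho\colon\R\to[0,1]$ be smooth, with $\varrho(T)=0$ for $T\le1$ and $\varrho(T)=1$ for $T\ge2$. Put
\[
\cM_\varrho(\phi,s)=\int_0^\infty\varrho(T)N(\phi,T)T^{-s}\,\frac{dT}{T}.
\]
This differs from $\cM(\phi,s)$ by an entire function that is $O(\|\phi\|_0)$ for $\operatorname{Re}s\ge s_0$. The Euler vector field $\theta$ of $V_\R$ preserves $\cD_B$, and $T\partial_TN(\phi,T)=-N(\theta\phi,T)$. Integrating by parts twice gives
\[
s^2\cM_\varrho(\phi,s)=\cM_\varrho(\theta^2\phi,s)+O(\|\phi\|_1),\qquad \operatorname{Re}s\ge s_0 .
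\]
So $\cM_\varrho(\phi,s)\ll\|\phi\|_k(1+|s|)^{-2}$ away from $\cE$, for a suitable $k$. Apply Mellin inversion and move the contour to $\operatorname{Re}s=s_0$. The residue at $c\in\cE$ is $T^cQ_{c,\phi}(\log T)$.
\end{proof}

\begin{ex}[Binary quartic forms]\label{ex:quartic}
Let $\Gamma=\SL_2(\Z)$, and let $L$ be the lattice of integral binary quartic forms. For $\lambda=\operatorname{diag}(l,-l)$, the weights are $\pm4l,\pm2l,0$, and $\alpha(\lambda)=2\rho(\lambda)=2l$. The vertices are $l=0,\frac14,\frac12$, with $E=5,\frac92,5$. Hence $\cE=5-\frac12\Z_{\ge0}$.

Normalize the invariants $I$ and $J$ as in \cite{BS2}. Take $\hgt=(I^6+J^4)^{1/12}$ and $\omega=1$. The closed orbits with $\hgt\ne0$ that are not stable consist of the forms $cq^2$. Here $c\in\Z\setminus\{0\}$, and $q$ is a primitive quadratic form with $\disc q\neq0$, unique up to sign. We have $I=(c\disc q)^2$ and $J=-2(c\disc q)^3$.

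Let $\xi_2(s)$ be the sum of $e(q)|\disc q|^{-s}$ over all classes of integral quadratic forms with $\disc q\ne0$. It is meromorphic on $\C$ by Theorem \ref{thm:zeta}. Indefinite anisotropic forms have $e(q)=0$. The $m$ classes of discriminant $m^2$ have $e(q)=-\frac12$. Thus $\xi_2(s)=\sum_{N\ge1}H(N)N^{-s}-\frac12\zeta(2s-1)$, with $H(N)$ the Hurwitz class number. Restricting to primitive $q$ divides this by $\zeta(2s)$. We obtain
\[
\sum_{x\in\Gamma\back L,\ \disc x\neq0}\frac{\hgt(x)^{-s}}{|\Gamma_x|}=\xi(s)-17^{-s/12}\,\frac{\zeta(s)}{\zeta(2s)}\,\xi_2(s).
\]
So the left side is meromorphic on $\C$. The factor $1/\zeta(2s)$ indicates why the orbits that are closed but not stable are included in Theorem \ref{thm:zeta}.
\end{ex}

\begin{ex}[Ternary cubic forms]
Let $\bG=\SL_3$ and $V=\operatorname{Sym}^3$. The weights are $0$, the six roots, $2\alpha_1+\alpha_2$, $\alpha_2-\alpha_1$ and $-\alpha_1-2\alpha_2$. In the coordinates $(\alpha_1,\alpha_2)$ the vertices are
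\[
(0,0),\quad(1,0),\quad(0,\tfrac12),\quad(0,1),\quad(1,1),\quad(2,1),
\]
with $E=10,8,9,9,9,10$. Hence $\cE=\{10\}\cup(9-\frac12\Z_{\ge0})$. In terms of the height $X=T^{12}$ of \cite{BS3}, the smoothed counts have complete expansions. Their possible orders are $X^{5/6},X^{3/4},X^{17/24},\dots$, up to logarithms.
\end{ex}

\section{From smoothed counts to sharp counts}\label{s:sharp}

We now prove Theorem \ref{thm:sharp}. Since $\Gamma$ is torsion-free, all points of $L\cap\Omega$ have trivial stabilizer in $\Gamma$.

\subsection{The exponents}
For $S\subset\{1,\dots,n\}$, let $V_S$ be the corresponding coordinate subspace. Put
\[
\Lambda_S=\{\lambda\in\fa^+\mid w_i(\lambda)\ge-1\text{ for }i\in S\},\qquad E_S(\lambda)=\sum_{i\in S}(1+w_i(\lambda))-2\rho(\lambda).
\]
Call $S$ \emph{admissible} if $V_S$ contains a point of $\Omega\cap\bG(\Q)L$. The full set is admissible, because $\Omega$ is an open cone. If $S$ is admissible, then $V_S$ contains a stable point. By the Hilbert--Mumford criterion, no nonzero $H\in\fa$ satisfies $w_i(H)\ge0$ for all $i\in S$. So $\Lambda_S$ is a compact polytope. It contains a neighbourhood of $0$ in $\fa^+$.

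The set $\Lambda$ is the union of these polytopes. We have $E_S\le E$ on $\Lambda_S$, with equality at $\lambda$ if $V_S=V_\lambda$. Hence the subset of $\Lambda$ where $E=a$ is the union of the faces $\Lambda_S\cap\{E_S=a\}$, for $S$ admissible.

Consider an affine function $E'$ on an $r$-dimensional compact polytope. If it attains its maximum $a'$ on a face of dimension $b'$, then $\tau^r\int e^{\tau E'}\asymp e^{a'\tau}\tau^{b'}$ for $\tau\ge1$. Therefore, for admissible $S$, standard $P$ and $T\ge3$,
\begin{equation}\label{eq:laplace}
\int_{(\log T)\Lambda_S\,\cap\,\fa_P}e^{-2\rho(H)}\prod_{i\in S}\big(Te^{w_i(H)}\big)\,dH\ll T^a(\log T)^b .
\end{equation}
For $P$ minimal and a suitable admissible $S$, the reverse inequality holds too.

Since $0\in\Lambda$ and $E(0)=n$, we have $a\ge n$. The following lemma gives the last assertion of Theorem \ref{thm:sharp}.

\begin{lem}
There is a nonzero homogeneous invariant $\Delta_0$ that vanishes at all points that are not stable, and such that $E(\lambda)\le n$ whenever $\Delta_0|_{V_\lambda}\neq0$.
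\end{lem}
\begin{proof}
Take the union of the non-stable locus and the Zariski closures of those sets $\bG V_\lambda$ that are not dense. There are finitely many $V_\lambda$, and stable points exist. So this union is a proper closed $\bG$-stable cone defined over $\Q$. Any point outside it has a closed orbit, which is separated from it by an invariant. Hence some nonzero homogeneous invariant $\Delta_0$ over $\Q$ vanishes on it.

If $\Delta_0|_{V_\lambda}\ne0$, then $\bG V_\lambda$ is dense. By generic smoothness there is $x\in V_\lambda(\R)$ with $\fg x+V_\lambda(\R)=V_\R$. Grade $\fg$ and $V_\R$ by the eigenvalues of $\lambda$. For $c\ge0$ we have $\fg_{\ge-c}\,x\subset V_{\ge-1-c}$, and $V_{\ge -1-c}$ contains $V_\lambda(\R)$. Hence $\dim V_{<-1-c}\le\dim\fg_{<-c}$. Integrating over $c\ge0$ gives
\[
\sum_i\max\big(0,-1-w_i(\lambda)\big)\le2\rho(\lambda).
\]
Since $\sum_iw_i=0$, this is the inequality $E(\lambda)\le n$.
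\end{proof}

\subsection{Upper and lower bounds}\label{ss:bounds}

\begin{lem}\label{lem:bounds}
(1) For large $T$ we have $N_\Omega(T)\asymp T^a(\log T)^b$.

\smallskip\noindent
(2) Put $\delta_0=1/(2d^2)$. Uniformly in $0<\varepsilon\le1$ and $T\ge3$, the number of orbits counted by $N_\Omega(T)$ with $|\Delta(x)|\le\varepsilon T^d$ is $O\big(\varepsilon^{\delta_0}T^a(\log T)^b\big)$.
\end{lem}
\begin{proof}
\emph{Upper bound.} Let $x\in L\cap\Omega$ with $\hgt(x)\le T$. By Lemma \ref{lem:KN}(2), the minimum of $F_x$ is $O(T^2)$. So $F_x\le C_1T^2$ on a ball of radius $1$ in $X$, for a constant $C_1$. By unfolding, the number of $\Gamma$-orbits in any $\Gamma$-stable set $\mathcal X$ of such points is
\[
\ll\int_Y\#\{x\in\mathcal X\mid F_x(z)\le C_1T^2\}\,\vol(z).
\]
Work in a chart, and choose an integer $M\ge1$ with $M\gamma^{-1}L\subset\Z^n$. By \eqref{eq:box}, the integer vector $x'=M\gamma^{-1}x$ satisfies
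\[
|x_i'|\le B_i:=T'e^{w_i(H)},
\]
where $T'\ge T$ is a constant multiple of $T$. Put $S=\{i\mid B_i\ge1\}$. Then $x'\in V_S$. If any $x$ occurs, $S$ is admissible and $H\in(\log T')\Lambda_S$. The number of $x'$ is $O(\prod_{i\in S}B_i)$. Now \eqref{eq:chart} and \eqref{eq:laplace} give the upper bound in (1).

\medskip\noindent
\emph{Proof of (2).} It suffices to show that the condition $0<|\Delta(x')|\ll\varepsilon T^d$ saves a factor $\varepsilon^{\delta_0}$ in this count of integer vectors. We may assume that $\Delta$ has integer coefficients and that $\varepsilon$ is small. Since $\Delta$ is invariant, each of its monomials $\prod x_i^{m_i}$ satisfies $\prod B_i^{m_i}=T'^d$.

Put $B_*=\varepsilon^{-1/(2d)}$, and fix the coordinates $x'_i$ with $B_i<B_*$. Then $\Delta$ becomes an integer polynomial in the other coordinates. If it is zero, there is nothing to count. Otherwise, substitute $x_i'=B_iu_i$ to obtain a polynomial $p(u)$. One of its coefficients has absolute value at least $T'^dB_*^{-d}$. So its supremum norm on the cube $|u_i|\le2$ satisfies $\|p\|\gg\varepsilon^{1/2}T^d$.

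We are thus counting points of a grid of mesh at most $1/B_*$ at which $|p|\ll\varepsilon^{1/2}\|p\|$. On the grid cells of these points we have
\[
|p|\ll(\varepsilon^{1/2}+B_*^{-1})\|p\|\ll\varepsilon^{1/(2d)}\|p\|.
\]
By the Remez inequality \cite{BG}, the subset of the cube on which a nonzero polynomial of degree at most $d$ satisfies $|p|\le\eta\|p\|$ has measure $O(\eta^{1/d})$. So the proportion of grid points in question is $O(\varepsilon^{\delta_0})$.

\medskip\noindent
\emph{Lower bound.} Choose an admissible $S$ for which \eqref{eq:laplace} is sharp with $P$ minimal. Choose $\gamma\in\bG(\Q)$ such that $\gamma^{-1}L$ meets $V_S(\R)\cap\Omega$, and take a chart with this $\gamma$ and this $P$. Let $\mathcal B$ be a closed ball of $V_S(\R)$ contained in $\Omega$. Put $\mathcal B'=h(D\times[0,1]^r)\,\mathcal B$. This is a compact subset of $\Omega$, so $\hgt\le C_2$ on it for some $C_2$.

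The action of $G$ on the stable locus is proper \cite[Corollary 2.5]{MFK}. So the set of $gK$ with $g^{-1}x/T\in\mathcal B'$ has volume bounded independently of $x$ and $T$. Unfolding and using \eqref{eq:chart}, we get
\[
N_\Omega(C_2T)\gg\int_{\fa^+}e^{-2\rho(H)}\,\#\{x'\in\gamma^{-1}L\mid T^{-1}e^{-H}x'\in\mathcal B\}\,dH .
\]
The set $\gamma^{-1}L\cap V_S$ contains a coset of a lattice in $V_S$. Let $C_3$ be a large constant. For $H\in\log(T/C_3)\Lambda_S$ and $i\in S$, we have $Te^{w_i(H)}\ge C_3$. So the cardinality in the integral is $\gg\prod_{i\in S}Te^{w_i(H)}$. The lower bound follows from the reverse inequality in \eqref{eq:laplace}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $\varepsilon=e^{-j}$ with $j\ge1$. Since the height is Lipschitz, the subsets $\{f\le1-\varepsilon\}$ and $\{f\ge1\}$ of $\R^m$ have distance $\gg\varepsilon$. Choose a smooth function $\chi_j\colon\R^m\to[0,1]$ that is $1$ on the first and $0$ on the second, with derivatives of order $k$ of size $O(\varepsilon^{-k})$. With $\varrho$ as in \S\ref{ss:proofs}, put
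\[
\phi_j=1_\Omega\cdot\varrho(2|\Delta|/\varepsilon)\cdot\chi_j(p_1,\dots,p_m).
\]
Then $\phi_j\in\cD_1$ and $\|\phi_j\|_k\ll\varepsilon^{-k}$. By Lemma \ref{lem:bounds}(2),
\begin{equation}\label{eq:sandwich}
N(\phi_j,T)\le N_\Omega(T)\le N\big(\phi_j,T/(1-\varepsilon)\big)+O\big(\varepsilon^{\delta_0}T^a(\log T)^b\big).
\end{equation}

Choose $\eta>0$ such that $[a-\eta,a)$ does not meet $\cE$. Apply Theorem \ref{thm:expansion} with $s_0=a-\eta$. By \eqref{eq:sandwich} and Lemma \ref{lem:bounds}(1), all terms that grow faster than $T^a(\log T)^b$ vanish. So there are polynomials $Q_j$ of degree at most $b$ with
\[
e^{-a\tau}N(\phi_j,e^\tau)=Q_j(\tau)+O(e^{kj-\eta\tau}).
\]
Put $C=2+(k+1)/\eta$. For $\tau\ge Cj$ the error is $O(\varepsilon)$, and therefore $Q_j(\tau)\ll\tau^b$ uniformly in $j$. By the equivalence of norms on polynomials of bounded degree, applied on $[\tau,2\tau]$, we also have $Q_j'(\tau)\ll\tau^{b-1}$ in this range. Hence \eqref{eq:sandwich} yields
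\begin{equation}\label{eq:approx}
e^{-a\tau}N_\Omega(e^\tau)=Q_j(\tau)+O(e^{-\delta_0j}\tau^b),\qquad\tau\ge Cj .
\end{equation}

Compare \eqref{eq:approx} for $j$ and $j+1$ on the interval $[C(j+1),2C(j+1)]$. This shows that the coefficients of $Q_{j+1}-Q_j$ are $O(e^{-\delta_0j}j^b)$. So the $Q_j$ converge to a polynomial $Q$, and the coefficients of $Q-Q_j$ satisfy the same bound. Taking $j=\lfloor\tau/C\rfloor$ in \eqref{eq:approx}, we obtain
\[
N_\Omega(T)=T^aQ(\log T)+O(T^{a-\delta})
\]
for every $\delta<\delta_0/C$. By the lower bound in Lemma \ref{lem:bounds}(1), $Q$ has degree $b$ and positive leading coefficient. \qed

\begin{ex}[Binary forms of any degree]
Let $V$ be the space of binary forms of degree $D\ge3$, with $L$ a lattice, $\Delta$ the discriminant and $\Omega=\{\Delta\neq0\}$. This representation of $\SL_2$ is not coregular for $D\ge5$. In the coordinate $l$ of Example \ref{ex:quartic}, we have $\Lambda=[0,\frac1{D-2}]$. On this interval
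\[
E=\max\big(D+1-2l,\ D+(D-2)l\big).
\]
The maximum $D+1$ is attained only at the two endpoints. So for every Lipschitz height, the weighted number of classes of integral forms of nonzero discriminant and height at most $T$ is $cT^{D+1}+O(T^{D+1-\delta})$, with $c>0$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{BGV} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{BS2} M. Bhargava, A. Shankar, \emph{Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves}, Ann. of Math. 181 (2015), 191--242.

\bibitem{BS3} M. Bhargava, A. Shankar, \emph{Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank 0}, Ann. of Math. 181 (2015), 587--621.

\bibitem{BSW} M. Bhargava, A. Shankar, X. Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.

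\bibitem{Birkes} D. Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math. 93 (1971), 459--475.

\bibitem{BHC} A. Borel, Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem{BoSe} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

\bibitem{BG} Yu. Brudnyi, M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR-Izv. 7 (1973), 345--356.

\bibitem{GM} M. Goresky, R. MacPherson, \emph{The topological trace formula}, J. Reine Angew. Math. 560 (2003), 77--150.

\bibitem{Harder} G. Harder, \emph{A Gauss--Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971), 409--455.

\bibitem{MQ} V. Mathai, D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), 85--110.

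\bibitem{Melrose} R. Melrose, \emph{Calculus of conormal distributions on manifolds with corners}, Int. Math. Res. Not. (1992), 51--61.

\bibitem{MSY} A. Mihatsch, S. Sankaran, T. Yang, \emph{Gaussian test functions and Jacquet--Rallis transfer}, arXiv:2508.12598.

\bibitem{MFK} D. Mumford, J. Fogarty, F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem{RS} R. Richardson, P. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. 42 (1990), 409--429.

\bibitem{Sak} Y. Sakellaridis, \emph{The Schwartz space of a smooth semi-algebraic stack}, Selecta Math. 22 (2016), 2401--2490.

\bibitem{SS} M. Sato, T. Shintani, \emph{On zeta functions associated with prehomogeneous vector spaces}, Ann. of Math. 100 (1974), 131--170.

\bibitem{Serre} J.-P. Serre, \emph{Cohomologie des groupes discrets}, in: Prospects in mathematics, Ann. of Math. Studies 70, 1971, 77--169.

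\bibitem{SSSV} A. Shankar, A. Siad, A. Swaminathan, I. Varma, \emph{Geometry-of-numbers methods in the cusp}, arXiv:2110.09466.

\bibitem{ST} A. Shankar, T. Taniguchi, \emph{Secondary terms in the first moment of $|\mathrm{Sel}_2(E)|$}, arXiv:2412.00995.

\bibitem{Shintani} T. Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan 24 (1972), 132--188.

\bibitem{Yukie} A. Yukie, \emph{On Shintani zeta functions for $\mathrm{GL}(2)$}, Trans. Amer. Math. Soc. 350 (1998), 5067--5094.

\end{thebibliography}

\end{document}
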